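\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textheight=24cm,textwidth=16cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\B}{\{0,1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{Number of fixed points in Boolean networks\\ with few disjoint cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a digraph, let $\tau$ be the minimum size of a feedback vertex set of $G$, and let $\nu$ be its maximum number of vertex-disjoint cycles. Aracena, Richard and Salinas bounded the number of fixed points of a monotone Boolean network on $G$ in terms of $\tau$ and $\nu$, and asked for the right bound in terms of $\nu$ alone. We prove that every Boolean network on $G$ has at most $2^{O(\nu^{18})}$ fixed points. This follows from a short proof that $\tau=O(\nu^{18})$ for every digraph; the best exponent previously obtained was $20\,031\,569$. In the other direction, we construct monotone networks with $2^{\Omega(\nu\log\nu)}$ fixed points, and general networks with $2^{\Omega(\nu(\log\nu/\log\log\nu)^2)}$ fixed points. In particular, the bound $\tau=O(\nu\log\nu)$ of Erd\H{o}s and P\'osa for undirected graphs is false for digraphs.
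\end{abstract}

\section{Introduction}

A {\em Boolean network} is a map $f:\B^n\to\B^n$. It is {\em monotone} if it preserves the componentwise order. Its {\em interaction graph} is the digraph on $\{1,\dots,n\}$ with an arc $uv$ whenever the component $f_v$ depends on $x_u$. These maps model gene and neural networks \cite{R19} and describe solutions of network coding problems \cite{R07,GR11}. In both settings the digraph is known while the map is not, and one asks how many fixed points the digraph allows.

\medskip
Write $\phi(G)$ for the largest number of fixed points of a Boolean network with interaction graph $G$, and $\phi_m(G)$ for the same maximum over monotone networks. Let $\tau=\tau(G)$ be the least size of a {\em feedback vertex set}, that is, a set of vertices meeting all cycles. Let $\nu=\nu(G)$ be the largest number of vertex-disjoint cycles. The {\em feedback bound} \cite{R07,A08} states that $\phi(G)\leq 2^\tau$.

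Aracena, Richard and Salinas \cite{ARS17} showed that the fixed points of a monotone network form a lattice that embeds in $\B^\tau$ and has no chain of size $\nu+2$. They deduced that
\begin{equation}\label{eq:ars}
\phi_m(G)\leq 2+\text{the sum of the $\nu-1$ largest binomial coefficients }\tbinom{\tau}{i}.
\end{equation}
For $\nu\geq2$ the right-hand side is at least $2^\tau/(\tau+1)$, so its exponent is still governed by $\tau$. They asked for the order of magnitude of $\phi_m(k)$, the maximum of $\phi_m(G)$ over the digraphs with $\nu\leq k$. Define $\phi(k)$ and $h(k)$ in the same way from $\phi(G)$ and $\tau(G)$. Then
\[
k\leq\log\phi_m(k)\leq\log\phi(k)\leq h(k).
\]

The finiteness of $h(k)$ was conjectured by Younger and proved by Reed, Robertson, Seymour and Thomas \cite{RRST96}, with a non-elementary bound. Hatzel, Kreutzer, Milani and Muzi reduced this to a tower of height $8$ (see \cite{HKMM}). A recent preprint of Campos, Ibiapina, Lopes, Nogueira and Sau \cite{CILNS26} gives the first polynomial bound, $h(k)=O(k^{20\,031\,569})$, through the directed grid theorem. Small exponents were known for relaxed packings: if each vertex may lie in two of the cycles, the bound is $O(k^6)$ \cite{MMPRS22}.

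The best lower bound on $h(k)$ that we know of is $\Omega(k\log k)$ \cite{RRST96,S95}, which is the true order for undirected graphs \cite{EP65}. For fixed points, the products of cycles studied by Gadouleau and Riis \cite{GR11} give $\log\phi(k)=\Omega(k\log k/\log\log k)$. We know of no earlier statement that $\phi_m(k)$ is more than exponential.

\subsection{Results}

\subsubsection{Upper bound}

Our main result (Theorem~\ref{thm:upper}) is
\[
\log\phi_m(k)\leq\log\phi(k)\leq h(k)=O(k^{17}\log^{44}k).
\]
Thus the lattice of \cite{ARS17} always embeds in a cube of dimension $O(\nu^{18})$. The proof uses no grid theorem. Apart from the theorems of Menger, Tur\'an and Erd\H{o}s--Szekeres, it relies only on Seymour's theorem on fractional packings \cite{S95}.

\subsubsection{Lower bound for monotone networks}

We show (Theorem~\ref{thm:monotone}) that
\[
\log\phi_m(k)=\Omega(k\log k).
\]
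More precisely, for every $\varepsilon>0$ there are digraphs with $\nu=O(\tau/\log\tau)$ and $\phi_m(G)\geq2^{(1-\varepsilon)\tau}$. So the exponent in \eqref{eq:ars} is asymptotically optimal even when $\nu$ is much smaller than $\tau$.

\subsubsection{Lower bound for general networks}

In view of this and of the undirected case, it is natural to expect that the three functions $\log\phi_m(k)$, $\log\phi(k)$ and $h(k)$ all have order $k\log k$. We disprove this for the last two (Theorem~\ref{thm:general}):
\[
h(k)\geq\log\phi(k)=\Omega\left(k\Big(\frac{\log k}{\log\log k}\Big)^2\right).
\]
The exact orders of the three functions remain open.

\subsection{Notations and basic definitions}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the logarithm in base two. In a digraph, walks, paths and cycles are directed, and only walks may repeat vertices. {\em Disjoint} means vertex-disjoint, and a {\em packing} is a collection of disjoint cycles. For a set $X$ of vertices, $G[X]$ is the subgraph induced by $X$, and $G\setminus X$ is obtained by deleting $X$. A {\em graph} is simple and undirected.

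\subsection{Organization}

The upper bound is proved in Section~\ref{sec:upper}, and the two lower bounds in Sections~\ref{sec:monotone} and~\ref{sec:general}. These three sections can be read independently. Section~\ref{sec:conclusion} discusses what is left open.

\section{Upper bound}\label{sec:upper}

Throughout this section, $k\geq2$ is an integer and
\[
m=2k^2,\qquad s=20k^3.
\]
We first show that a structure called a closed ladder contains $k$ disjoint cycles. We then show that if $\nu<k$ and $\tau$ is large, some path can be followed closely while avoiding any small set of vertices. Finally, we turn such a path into a closed ladder.

\subsection{Closed ladders and disjoint cycles}

The following is a variant of the paths of sets of \cite{CC16} and of the cycles of well-linked sets of \cite{HKMM}. It asks only for single paths inside each set.

\begin{definition}
A {\em ladder} of length $g$ in $G$ consists of $s$ disjoint paths $Q_1,\dots,Q_s$, the {\em wires}, and $g$ disjoint sets of vertices $S_1,\dots,S_g$, the {\em slabs}, such that:
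\begin{enumerate}
\item each wire meets $S_1,\dots,S_g$ in this order, each in a non-empty subpath;
\item for all $i\in[g]$ and $a,b\in[s]$, there is a path in $G[S_i]$ from the first vertex of $Q_a$ in $S_i$ to the last vertex of $Q_b$ in $S_i$.
\end{enumerate}
The ladder is {\em closed} if $G$ has $m$ disjoint {\em return paths}, each going from the end of a wire to the start of a wire, with no internal vertex in a wire or a slab.
\end{definition}

We identify a wire with its index. A run of consecutive slabs $S_i,\dots,S_j$ {\em realizes} a bijection $\gamma:K\to K'$ between two sets of wires if there are disjoint paths, one for each $a\in K$, from the first vertex of $Q_a$ in $S_i$ to the last vertex of $Q_{\gamma(a)}$ in $S_j$, that use only these slabs and the parts of the wires between them. Every run realizes the identity maps, and maps realized by adjacent runs can be composed. We use two other ways of realizing maps.
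\begin{itemize}
\item[(R1)] {\em If $|K|=|K'|=r$, every run of $r$ slabs realizes some bijection from $K$ to $K'$.}

Indeed, a set of fewer than $r$ vertices misses a wire of $K$, a wire of $K'$ and a slab of the run. We can pass from the first wire to the second inside that slab, so Menger's theorem applies.
\item[(R2)] {\em Let $a\in K$ and $b\notin K$. If a slab contains a path from $Q_a$ to $Q_b$ that meets no wire of $K\setminus\{a\}$, then it realizes the map that sends $a$ to $b$ and fixes the rest of $K$.}
\end{itemize}

A {\em window} is a run of $4k$ slabs with at least $m$ slabs before it and at least $m$ slabs after it. Given a window and a set $W$ of wires, let $B_W$ be the graph on $W$ in which two wires are adjacent if some slab of the window contains a path from one of them to the other that meets no third wire of $W$. The wires of $W$ met successively by a path in a slab of the window form a walk in $B_W$. In particular, $B_W$ is connected.

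The next lemma combines two known ideas. The alternative between many leaves and a long path of degree-two vertices is from \cite{LS15,CC16}, and the use of a monotone subsequence to close cycles is from \cite{RRST96}.

\begin{lemma}\label{lem:flat}
Suppose that $G$ has a closed ladder with a window for which every spanning tree of $B_{[s]}$ has at most $k$ leaves. Then $\nu\geq k$.
\end{lemma}

\begin{proof}
Take a spanning tree of $B_{[s]}$ with as many leaves as possible. It is the union of fewer than $2k$ paths whose internal vertices have degree two in the tree. Since $(s-1)/(2k)\geq4m+4$, it contains such a path $p_{-2m-2},\dots,p_{2m+2}$.

We claim that $p_i$ has degree two in $B_{[s]}$ if $|i|<2m$. Otherwise there is an edge $p_iu$ outside the tree. The path of the tree from $p_i$ to $u$ begins with $p_i,v_1,v_2$, where $v_1$ and $v_2$ have degree two in the tree. Replace the edge $v_1v_2$ by $p_iu$. If $u=v_2$ we gain one leaf, and otherwise we gain two and lose at most one. This contradiction proves the claim.

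Each slab of the window contains a path from the wire $p_0$ to the wire $p_{2m}$. Stop it when it first meets $p_{2m}$ or $p_{-2m}$. By symmetry, we may assume that it stops at $p_{2m}$ in at least $2k$ slabs, which we call {\em positive}. By the claim, the indices of the wires met by the stopped path change by at most one at each step. Hence, for all $1\leq a<b\leq2m$, a positive slab contains a path from $p_a$ to $p_b$ that meets only the wires $p_a,\dots,p_b$.

Let $1\leq a_1<\dots<a_r\leq m<b_1<\dots<b_r\leq2m$ with $r\leq2k$. Using (R2) in successive positive slabs, move $p_{a_r}$ to $p_{b_r}$, then $p_{a_{r-1}}$ to $p_{b_{r-1}}$, and so on. This shows that the window realizes the increasing bijection $p_{a_i}\mapsto p_{b_i}$.

Now apply (R1) to the $m$ slabs on each side of the window, and use the return paths. We obtain $m$ disjoint paths that leave the window on the wires $p_{m+1},\dots,p_{2m}$ and come back to its beginning on the wires $p_1,\dots,p_m$. By the Erd\H{o}s--Szekeres theorem, the bijection they define is increasing on $k$ wires or decreasing on $2k$ wires. Complete the corresponding paths by the increasing bijection inside the window. The resulting permutation is the identity on $k$ elements or the reversal of $2k$ elements. In both cases we get $k$ disjoint cycles.
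\end{proof}

When every window has a tree with many leaves, we will count realized permutations. We need an isoperimetric inequality, which is a close relative of the logarithmic Sobolev inequality for random transpositions \cite{LY98}.

\begin{lemma}\label{lem:iso}
Let $F$ be a non-empty set of permutations of $[k]$ such that $|\sigma F\setminus F|\leq\eta|F|$ for every transposition $\sigma$. Then $|F|\geq(k!)^{1-\eta}$.
\end{lemma}

\begin{proof}
Say that two elements of $F$ are {\em $j$-equivalent} if their inverses agree on $\{j+1,\dots,k\}$. For $\gamma\in F$, let $n_j(\gamma)$ be the size of its $j$-class, so that $n_1=1$ and $n_k=|F|$. Let $d_j(\gamma)$ be the number of $i\leq j$ with $(i\,j)\gamma\in F$, where $(j\,j)$ is the identity.

Let $j\geq2$, let $A$ be a $j$-class, and let $A'\subseteq A$ be a $(j-1)$-class. All $\gamma\in A'$ have the same value $a=\gamma^{-1}(j)$. The map $(\gamma,i)\mapsto(i\,j)\gamma$ is injective on $A'\times[j]$, because $(i\,j)\gamma$ sends $a$ to $i$. Hence $\sum_{\gamma\in A'}d_j(\gamma)\leq|A|$. Multiply by $|A'|/|A|$ and sum over all $(j-1)$-classes. For $\gamma$ uniform in $F$ this gives $\mathbb{E}[d_jn_{j-1}/n_j]\leq1$, and Jensen's inequality gives $\mathbb{E}\ln d_j\leq\mathbb{E}\ln(n_j/n_{j-1})$.

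By concavity, $\ln d_j\geq\frac{d_j-1}{j-1}\ln j$. By hypothesis, $\mathbb{E}[d_j-1]\geq(1-\eta)(j-1)$. Summing over $j=2,\dots,k$ yields $\ln|F|\geq(1-\eta)\ln k!$.
\end{proof}

The growth argument below is in the spirit of Babai's local expansion lemma \cite{B91}, which is also used in \cite{CILNS26}.

\begin{lemma}\label{lem:ladder}
There is an integer $g=O(k^3\log^2k)$ such that every digraph with a closed ladder of length $g$ satisfies $\nu\geq k$.
\end{lemma}

\begin{proof}
Let $A=12k\ln k!$, and let $T=O(k^2\log^2k)$ be the least integer with $(1+\frac1{2A})^T>2\ln k!$. Set $g=2(m+5kT+k)$. By Lemma~\ref{lem:flat} we may assume that, for every window, $B_{[s]}$ has a spanning tree with more than $k$ leaves.

Choose $k$ return paths, the $j$th going from the end of $Q_{\omega(j)}$ to the start of $Q_{\alpha(j)}$. For a set $K$ of $k$ wires, let $F_i(K)$ be the set of bijections $\gamma:[k]\to K$ such that $S_1,\dots,S_i$ realize $\gamma\alpha^{-1}$. Let
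\[
\mu_i=\max_K|F_i(K)|,\qquad\theta_i=\ln(k!/\mu_i).
\]
The sets $F_i(K)$ increase with $i$, and $0\leq\theta_i\leq\ln k!$. We claim that
\begin{equation}\label{eq:decay}
\theta_i\geq\Big(1+\frac1{2A}\Big)\theta_{i+5k}\qquad\text{for }m\leq i\leq g/2-5k.
\end{equation}

Write $\mu=\mu_i$, $\mu'=\mu_{i+5k}$ and $F(K)=F_{i+k}(K)$. By (R1), we have $\mu\leq|F(K)|\leq\mu'$ for {\em every} $K$. Consider the window $S_{i+k+1},\dots,S_{i+5k}$ and a subtree of $B_{[s]}$ with exactly $k+1$ leaves. In this subtree, the sum of $\deg(v)-2$ over the vertices of degree at least three is $k-1$. So the set $W$ formed by these vertices and their neighbors in the subtree has size at most $4k$. The edges of the subtree inside $W$ are edges of $B_W$. Since $B_W$ is connected, they extend to a spanning tree of $B_W$, which has at least $k+1$ leaves by the same degree count.

Let $ab$ be an edge of $B_W$, given by a path from $Q_a$ to $Q_b$. Let $K\subseteq W$ be a set of $k$ wires that contains $a$ but not $b$, and let $K'=(a\,b)K$. By (R2), both $(a\,b)F(K)$ and $F(K')$ are contained in $F_{i+5k}(K')$. Therefore
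\begin{equation}\label{eq:step}
|(a\,b)F(K)\mathbin{\triangle}F(K')|\leq2(\mu'-\mu).
\end{equation}
This inequality is symmetric in $K$ and $K'$, so the direction of the path no longer matters.

Now let $K$ consist of $k$ leaves of the spanning tree of $B_W$, and put a token on each. Using one more leaf, any two tokens can be exchanged by three trips between leaves. This takes at most $12k$ steps, each moving a token along an edge to a free vertex. By \eqref{eq:step} and the triangle inequality, every transposition $\sigma$ of $K$ satisfies
\[
|\sigma F(K)\setminus F(K)|=\tfrac12|\sigma F(K)\mathbin{\triangle}F(K)|\leq12k(\mu'-\mu).
\]
Lemma~\ref{lem:iso} with $\eta=12k(\mu'/\mu-1)$ gives $\theta_{i+5k}\leq\ln(k!/|F(K)|)\leq A(\mu'/\mu-1)$. Since $\theta_{i+5k}\leq A$, we get
\[
\theta_i-\theta_{i+5k}=\ln\frac{\mu'}{\mu}\geq\ln\Big(1+\frac{\theta_{i+5k}}{A}\Big)\geq\frac{\theta_{i+5k}}{2A}.
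\]
This proves \eqref{eq:decay}.

It follows that $\theta_{m+5kT}<1/2$, so $\mu_{m+5kT}>k!/2$. Fix any set $K$ of $k$ wires. By (R1), for more than half of the bijections $\gamma:[k]\to K$, the first $g/2$ slabs realize $\gamma\alpha^{-1}$. The same argument with all arcs reversed shows that, for more than half of them, the last $g/2$ slabs realize $\omega\gamma^{-1}$. So the whole ladder realizes $\omega\alpha^{-1}$. Together with the chosen return paths, this gives $k$ disjoint cycles.
\end{proof}

\subsection{Robust spines}

Fix a feedback vertex set $I$ of size $\tau$, and let $D=G\setminus I$. For vertices $u,v$ of the acyclic digraph $D$, write $u\preceq v$ if $D$ has a path from $u$ to $v$, possibly of length zero.

\begin{definition}
A {\em spine} of length $\ell$ is a sequence $y_0\preceq\dots\preceq y_\ell$ of distinct vertices of $D$. A {\em companion} of the spine is a path of $D$ that goes from a vertex $y'_0$ to a vertex $y'_\ell$ through vertices $y'_0\preceq\dots\preceq y'_\ell$ such that
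\[
y_{i-1}\preceq y'_i\quad\text{and}\quad y'_{i-1}\preceq y_i\qquad\text{for all }i\in[\ell].
\]
The spine is {\em $(w,\lambda)$-robust} if, for every set $X$ of at most $w$ vertices, $G\setminus X$ contains a companion, and a walk from the end of this companion to its start that visits $I$ at most $\lambda$ times.
\end{definition}

We will find a spine by walking in the intersection graph of a family of cycles. We first pass to an expanding subgraph, by a standard argument (see \cite{KS96}).

\begin{lemma}\label{lem:expander}
Every graph with $N\geq2k$ vertices and no independent set of size $k$ has a subgraph $\Gamma$, with $n$ vertices and $\delta n$ edges say, such that:
\begin{enumerate}
\item the minimum degree of $\Gamma$ is at least $\delta$, and $\delta\geq N/(16k)$;
\item deleting at most $\delta/(24k)$ vertices from $\Gamma$ leaves a graph of diameter $O(\log^2k)$.
\end{enumerate}
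\end{lemma}

\begin{proof}
By Tur\'an's theorem the graph has at least $N^2/(4k)$ edges. Let $\varepsilon=1/\log(4k)$, so that $1/(2k)\leq\varepsilon\leq1/3$. Choose a non-empty subgraph $\Gamma$ that maximizes $\delta/n^\varepsilon$. As $n\geq\delta$, we have $\delta^{1-\varepsilon}\geq\delta/n^\varepsilon\geq N^{1-\varepsilon}/(4k)$. Hence $\delta/N\geq(4k)^{-1-2\varepsilon}=1/(16k)$.

By maximality, every set $U$ of vertices of $\Gamma$ spans at most $\delta n(|U|/n)^{1+\varepsilon}\leq\delta|U|$ edges. Applying this to the complement of $U$, we see that at least $\delta|U|$ edges meet $U$. This gives the minimum degree. These edges lie in the set $U^+$ formed by $U$ and its neighbors, so $(|U^+|/n)^{1+\varepsilon}\geq|U|/n$. If $|U|\leq n/2$, it follows that
\[
|U^+|\geq2^{\varepsilon/(1+\varepsilon)}|U|\geq(1+\varepsilon/3)|U|.
\]

Delete at most $\delta/(24k)\leq\varepsilon\delta/12$ vertices. Every ball of radius one in the remaining graph has at least $\delta/2\geq n/(32k)$ vertices. Each further unit of radius multiplies its size by at least $1+\varepsilon/6$, until the size exceeds $n/2$. So any two balls of some radius $O(\log^2k)$ meet.
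\end{proof}

A {\em fractional packing} gives non-negative weights to the cycles, so that the cycles through each vertex have total weight at most one. Let $\nu_f$ be the largest possible total weight. Seymour \cite{S95} proved that $\tau=O(\nu_f\log\nu_f\log\log\nu_f)$. Since $\nu_f\leq\tau$, this implies that for $\tau\geq2$,
\begin{equation}\label{eq:seymour}
\nu_f\geq2\tau/L\qquad\text{for some $L\geq1$ with $L=O(\log^2\tau)$.}
\end{equation}
The next proof uses a family of walks in which every entry can be replaced in many ways. This device comes from work on the Tur\'an numbers of grids \cite{BJST23,GJLX23}.

\begin{lemma}\label{lem:spine}
There is a constant $c_0$ with the following property. Let $\ell$ and $w$ be positive integers. If $\nu<k\leq\tau$ and $\tau\geq c_0k^2\ell^4w\log^8\tau$, then $G$ has a $(w,c_0\log^4\tau)$-robust spine of length $\ell$.
\end{lemma}

\begin{proof}
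Let $M=12\ell+1$. If $c_0$ is large enough then $\tau>2^{17}k^2L^4M^4w$. Clear the denominators of a rational optimal fractional packing. By \eqref{eq:seymour} we get a family of $2N$ cycles, repetitions allowed, in which each vertex lies in at most $c$ cycles, with $N/c\geq\tau/L$. These cycles visit $I$ at most $c\tau\leq NL$ times in total. We can thus keep $N$ of them, each with at most $L$ vertices in $I$.

The intersection graph of these $N$ cycles has no independent set of size $k$. Let $\Gamma$, $n$ and $\delta$ be given by Lemma~\ref{lem:expander}, and let $p=\lfloor\delta/(2LM)\rfloor$. We have $\delta\geq N/(16k)>2^{13}kL^3M^4cw$ and $n\leq16k\delta$. Hence $p\geq\delta/(4LM)$, and
\begin{equation}\label{eq:parameters}
c\leq p<\delta,\qquad cw\leq\delta/(24k),\qquad p^3>8Mcw\,\delta n.
\end{equation}

\medskip
\noindent{\em Itineraries.}
For each edge $CC'$ of $\Gamma$, choose a common vertex $v(CC')$ of $C$ and $C'$. Order the neighbors $C'$ of each $C$ cyclically, according to the position of $v(CC')$ on $C$, breaking ties arbitrarily. An {\em itinerary} is a walk $(C_0,\dots,C_M)$ in $\Gamma$ such that, for $0<i<M$, the cycle $C_{i+1}$ is one of the $p$ neighbors of $C_i$ that follow $C_{i-1}$ in this order. Under this rule, two consecutive entries can be extended by one entry in exactly $p$ ways, forwards or backwards. So there are $2\delta np^{M-1}$ itineraries.

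Set $z_i=v(C_{i-1}C_i)$ for $i\in[M]$. The {\em trace} of the itinerary is the walk of $G$ from $z_1$ to $z_M$ that goes from each $z_i$ to $z_{i+1}$ by the subpath of $C_i$ between them. The itinerary is {\em good} if its trace avoids $I$. The trace is then a path of $D$, and $z_1\preceq\dots\preceq z_M$.

Fix $i$, the cycle $C_i$, and a vertex $u\in I$ on $C_i$. If the subpath from $z_i$ to $z_{i+1}$ contains $u$, then either $C_{i-1}$ contains $u$, or it is one of the last $p$ neighbors of $C_i$ placed before $u$. This leaves at most $c+p\leq2p$ choices for $C_{i-1}$, and then $p^{M-1}$ for the other entries. Thus at most $2MnLp^M\leq\delta np^{M-1}$ itineraries are not good, and at least $\delta np^{M-1}$ are good.

\medskip
\noindent{\em A family with replaceable entries.}
A {\em pattern} is obtained from an itinerary by erasing one entry. For every $j\geq0$, at most $2\delta np^{j-2}$ sequences of $j$ entries obey the rule above; for $j\leq1$ this holds because $p\leq\delta\leq n$. Counting the entries before and after the erased one separately, we find at most $(M+1)(2\delta n)^2p^{M-4}$ patterns.

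Start with all good itineraries. As long as some pattern matches at least one and at most $cw$ of the remaining itineraries, delete those itineraries. Each pattern is used at most once. So, by \eqref{eq:parameters}, the number of itineraries deleted is at most
\[
8Mcw\,\delta^2n^2p^{M-4}<\delta np^{M-1}.
\]
We are left with a non-empty family $\mathcal F$ of good itineraries such that any one entry of any member can be chosen in more than $cw$ ways without leaving $\mathcal F$.

\medskip
\noindent{\em The spine.}
Fix a member of $\mathcal F$, with vertices $z_1,\dots,z_M$, and let $y_i=z_{12i+1}$ for $0\leq i\leq\ell$. Let $X$ be a set of at most $w$ vertices. At most $cw$ of our cycles meet $X$. So we can replace the entries, one at a time and staying in $\mathcal F$, by cycles that avoid $X$. Do this in three rounds, one for each residue of the index modulo $3$.

Replacing $C_i$ affects only $z_i$ and $z_{i+1}$. So a round leaves unchanged one of any three consecutive vertices $z_j,z_{j+1},z_{j+2}$. It follows that the old $z_j$ reaches the new $z_{j+2}$ in $D$, and that the new $z_j$ reaches the old $z_{j+2}$. After the three rounds we have a good itinerary $(C'_0,\dots,C'_M)$ whose cycles avoid $X$ and whose vertices $z'_j$ satisfy
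\[
z_j\preceq z'_{j+6}\quad\text{and}\quad z'_j\preceq z_{j+6}\qquad\text{for }1\leq j\leq M-6.
\]

In particular $y_{i-1}\preceq z'_{12i-5}\preceq y_i$. Taking $X=\{y_i\}$ shows that $y_{i-1}\neq y_i$, so $y_0,\dots,y_\ell$ is a spine. For general $X$, the new trace is a companion that avoids $X$, with $y'_i=z'_{12i+1}$. Finally, by \eqref{eq:parameters} and Lemma~\ref{lem:expander}, $\Gamma$ has a path from $C'_M$ to $C'_0$ made of $O(\log^2k)$ cycles that avoid $X$. Following a subpath of each, we get a walk of $G\setminus X$ from $z'_M$ to $z'_1$ that visits $I$ only $O(L\log^2k)=O(\log^4\tau)$ times.
\end{proof}

\subsection{From robust spines to closed ladders}

A robust spine readily gives a long ladder. The difficulty is that the paths leading back to its beginning may cross it. As in \cite{RRST96,HKMM}, we look for a part of the ladder that they jump over. Here such a part exists because the way back visits $I$ only a few times.

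\begin{lemma}\label{lem:closing}
Let $g$ and $\lambda$ be positive integers, and let
\[
J=\lambda+2,\qquad w=s+mJ,\qquad\ell=5(J+2)(g+mJ)+5.
\]
If $G$ has a $(w,\lambda)$-robust spine of length $\ell$, then it has a closed ladder of length $g$.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_\ell$ be the spine, and fix a topological order $\leq$ of $D$. An arc $uv$ of $D$ is {\em short} if $y_j\preceq u$ and $v\preceq y_{j+3}$ for some $j$. A {\em lane} is a path of short arcs from a vertex $\leq y_2$ to a vertex $\geq y_{\ell-2}$. The part of a companion from $y'_1$ to $y'_{\ell-1}$ is a lane. So no set of $w$ vertices meets all lanes, and by Menger's theorem there are $w$ disjoint lanes. We call these the {\em wires}.

For $2\leq i\leq\ell-3$, every lane has an arc $uv$ with $u\leq y_i<v$. The index $j$ that makes this arc short satisfies $i-2\leq j\leq i$, so $y_{i-2}\preceq u$ and $v\preceq y_{i+3}$. Define the {\em layers} as the sets $\{v:y_i<v\leq y_{i+5}\}$ for $i=2,7,\dots,\ell-8$. Apply the previous observation to $i$ and to $i+5$. Every lane meets the layer, its first vertex in the layer reaches $y_{i+3}$, and $y_{i+3}$ reaches its last vertex in the layer. Since a layer is an interval of the order, we obtain:
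\begin{equation}\label{eq:layer}
\text{\em In a layer, there is a path from the first vertex of any lane to the last vertex of any lane.}
\end{equation}
Group the layers into $J+2$ consecutive intervals $U_0,\dots,U_{J+1}$, each the union of $g+mJ$ layers.

\medskip
For $j=J,J-1,\dots,1$ in turn, we either find a closed ladder or define a set $X_j$ of fewer than $m$ vertices. Let $Y_j=X_{j+1}\cup\dots\cup X_J$, and say that a wire is {\em $j$-clean} if it avoids $Y_j$. Let $Z_j$ be the set of vertices of $U_j\setminus Y_j$ from which a $j$-clean wire can be reached in $G[U_j\setminus Y_j]$. A {\em $j$-return} is a path of $G$ from the last vertex in $U_j$ of a $j$-clean wire to the first vertex in $U_j$ of a $j$-clean wire, with no internal vertex in $Z_j$.

Suppose that there are $m$ disjoint $j$-returns. At least $s$ wires are $j$-clean, and at least $g$ layers of $U_j$ avoid $Y_j$. Take the parts in $U_j$ of $s$ such wires, including the at most $2m$ wires that contain an end of one of these $j$-returns. As slabs, take the intersections of $Z_j$ with $g$ such layers. These wires and slabs lie in $Z_j$, and so do the paths between the wires given by \eqref{eq:layer}. We have therefore found a closed ladder. If there are no $m$ disjoint $j$-returns, Menger's theorem gives a set $X_j$ of fewer than $m$ vertices that meets every $j$-return.

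\medskip
Suppose, for a contradiction, that $X_1,\dots,X_J$ are all defined. Their union $X$ has fewer than $mJ$ vertices. So $X$ misses a wire $Q$, a layer of $U_0$ and a layer of $U_{J+1}$. It also misses a companion $P$ and a walk from the end of $P$ to its start with at most $\lambda$ visits to $I$. Using \eqref{eq:layer}, cross from $Q$ to $P$ in that layer of $U_{J+1}$. Then follow $P$ to its end, follow the walk to the start of $P$, and follow $P$ again to that layer of $U_0$, where we cross to $Q$. This is a walk $R$ of $G\setminus X$ from $Q\cap U_{J+1}$ to $Q\cap U_0$ that visits $I$ at most $\lambda$ times.

Removing these visits splits $R$ into at most $\lambda+1$ paths of $D$. For each of them, mark the least $i\in[J]$ such that it meets $Z_i$, if there is one. Some $j\in[J]$ is not marked. If one of these paths meets $Z_j$, then it meets some $Z_i$ with $i<j$, and it does so earlier because it is increasing. Stop $R$ at its first vertex in $Z_1\cup\dots\cup Z_{j-1}$, if there is one. The resulting walk $R'$ avoids $Z_j$.

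We now extend $R'$ at both ends. If it ends in $Z_i$ with $i<j$, continue inside $U_i\setminus Y_i$ to an $i$-clean wire. Otherwise $R'=R$ already ends on $Q$ in $U_0$. In both cases, follow the wire reached up to its first vertex in $U_j$. Since $Y_i\supseteq X_j\cup Y_j$ for $i<j$, this wire is $j$-clean and the extension avoids $X_j$. At the other end, prepend the part of $Q$ from its last vertex in $U_j$ to the start of $R'$. The walk obtained contains a $j$-return that avoids $X_j$, a contradiction.
\end{proof}

The three steps combine as follows.

\begin{theorem}[Upper bound]\label{thm:upper}
Every digraph $G$ with $\nu\geq2$ satisfies
\[
\log\phi_m(G)\leq\log\phi(G)\leq\tau=O(\nu^{17}\log^{44}\nu).
\]
\end{theorem}

\begin{proof}
By the feedback bound, only the estimate on $\tau$ needs a proof. Let $k=\nu+1$; we may assume that $\tau\geq k$. Take $g$ from Lemma~\ref{lem:ladder} and $\lambda=\lceil c_0\log^4\tau\rceil$. The numbers in Lemma~\ref{lem:closing} then satisfy $w=O(k^3\log^4\tau)$ and $\ell=O(k^3\log^8\tau)$. By Lemmas~\ref{lem:ladder} and~\ref{lem:closing}, $G$ has no $(w,\lambda)$-robust spine of length $\ell$. So Lemma~\ref{lem:spine} gives
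\[
\tau<c_0k^2\ell^4w\log^8\tau=O(k^{17}\log^{44}\tau).
\]
This implies $\log\tau=O(\log k)$, and the theorem follows.
\end{proof}

\section{Lower bound for monotone networks}\label{sec:monotone}

The construction rests on two familiar facts. The flows of a graph are fixed by its non-backtracking operator, as in the Ihara--Bass formula \cite{B92}. Also, every Boolean function on an antichain extends to a monotone function.

\begin{theorem}[Lower bound for monotone networks]\label{thm:monotone}
For every $0<\varepsilon<1$ there are a constant $C$ and digraphs $G$ with arbitrarily large $\tau$ such that
\[
\nu\leq C\tau/\log\tau\qquad\text{and}\qquad\phi_m(G)\geq2^{(1-\varepsilon)\tau}.
\]
Moreover, $\log\phi_m(k)=\Omega(k\log k)$.
\end{theorem}

\begin{proof}
Choose integers $\Delta\geq3$ and $b$ such that $q=\binom{b}{\lfloor b/2\rfloor}$ satisfies $(1-2/\Delta)\log q\geq(1-\varepsilon)b$. By a theorem of Erd\H{o}s and Sachs \cite{ES63}, for every $g\geq3$ there is a $\Delta$-regular graph $H$ of girth at least $g$ on a vertex set $[n]$ with $n\leq\Delta^g$. It has $m=\Delta n/2$ edges.

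A {\em flow} assigns a value $z_{uv}\in\Z_q$ to each ordered pair of adjacent vertices, so that $z_{uv}=-z_{vu}$ and $\sum_wz_{wu}=0$ for every $u$. The flows form the kernel of a homomorphism $\Z_q^m\to\Z_q^n$, so there are at least $q^{m-n}\geq2^{(1-\varepsilon)mb}$ of them. Every flow satisfies
\begin{equation}\label{eq:flow}
z_{uv}=\sum_{w\neq v}z_{wu},
\end{equation}
where $w$ ranges over neighbors of $u$. Encode $\Z_q$ by the points of $\B^b$ with $\lfloor b/2\rfloor$ ones. A flow $z$ becomes a point $\hat z\in\B^{2mb}$, with one block $\hat z_{uv}\in\B^b$ for each ordered pair.

Define a Boolean network $f$ as follows. For $i\in[b]$, set $f_{uv,i}(x)=1$ if and only if there is a flow $z$ such that $\hat z_{uv,i}=1$ and $\hat z_{wu}\leq x_{wu}$ for all neighbors $w\neq v$ of $u$. This network is monotone. Suppose that $x=\hat y$ for a flow $y$. The code is an antichain, so these inequalities force $z_{wu}=y_{wu}$, and then $z_{uv}=y_{uv}$ by \eqref{eq:flow}. They also hold for $z=y$. Hence $f(\hat y)=\hat y$.

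Let $G$ be the interaction graph of $f$. Each arc of $G$ goes from a block $wu$ to a block $uv$ with $w\neq v$. So a cycle of $G$ describes a closed non-backtracking walk of $H$, and has length at least $g$. It also meets a block $uv$ with $u>v$. Therefore
\[
\nu\leq2mb/g\qquad\text{and}\qquad(1-\varepsilon)mb\leq\log\phi_m(G)\leq\tau\leq mb\leq b\Delta^{g+1}.
\]
Letting $g$ tend to infinity proves the first assertion.

For the second, take $\varepsilon=1/2$ and the largest $g$ with $b\Delta^{g+1}\leq k$. The disjoint union of $\lfloor kg/(2mb)\rfloor\geq kg/(4mb)$ copies of $G$ has at most $k$ disjoint cycles. It carries a monotone network with at least $2^{kg/8}$ fixed points, and $g=\Omega(\log k)$.
\end{proof}

\section{Lower bound for general networks}\label{sec:general}

The {\em parity network} of a digraph is the Boolean network in which $f_v(x)$ is the sum modulo $2$ of the $x_u$ over the in-neighbors $u$ of $v$. Its interaction graph is the given digraph.

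We fix an integer $r\geq20$ and construct a digraph with $\phi(G)=2^\tau$ and $\tau\geq r^2\nu/4$. One factor $r$ comes from a product of $r$ cycles. For the other, we replace each vertex by many parallel tracks, which are shuffled at random when a coordinate completes a turn. The network can undo a shuffle by linear operations. Disjoint paths must keep their order between shuffles, so most of them need about $r$ turns to close up. Each coordinate shuffles at its own scale, which prevents paths from using the coarser shuffles to undo a finer one.

\subsection{The construction}

We begin with the strong product of $r$ cycles of length $r$, whose parity network was studied in \cite{GR11}, and add vertices that record the turns. Let $V_0=\Z_r^r$ and, for $j\in[r]$, let $V_j=\{(v,j):v\in V_0,\ v_j=0\}$. The digraph $H$ has vertex set $V_0\cup\dots\cup V_r$, and the vertices of $V_j$ have {\em level} $j$. There is an arc from each $(v,j)$ to $v$. In addition, for each $v\in V_0$ and each non-empty $S\subseteq[r]$ with indicator vector $e_S$, there is an arc that starts at $v-e_S$. It ends at $v$ if $v_j\neq0$ for all $j\in S$. Otherwise it ends at $(v,j)$, for the largest $j\in S$ with $v_j=0$. Thus $H$ has $(2r)^r$ arcs.

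Between two successive visits of a walk to $V_0$, each coordinate increases by $0$ or $1$, and at least one increases. So every closed walk visits a vertex of positive level, and for $j\geq1$:
\begin{equation}\label{eq:turns}
\text{\em A closed walk of $H$ that visits $V_j$ $i$ times visits $V_0$ at least $ri$ times.}
\end{equation}
In particular, the points of $V_0$ with a zero coordinate form a feedback vertex set of $H$, of size
\[
d=r^r-(r-1)^r\geq r^r/2.
\]
The fixed points of the parity network of $H$ correspond to the solutions of the equations $\sum_{S\subseteq[r]}x_{v-e_S}=0$ for $v\in V_0$. The matrix of this system is the $r$th Kronecker power of the sum of the identity and the cyclic shift on $\F_2^r$, so it has rank $(r-1)^r$. Hence there are $2^d$ fixed points.

\medskip
A {\em circuit} is an acyclic digraph with a sequence of sources, its {\em inputs}, and a disjoint sequence of sinks, its {\em outputs}. It computes a linear map over $\F_2$: the other sources get the value $0$, and each remaining vertex adds the values of its in-neighbors. It is {\em order-preserving} if any two disjoint paths from inputs to outputs end in the same order as they start. The next lemma is a form of the classical planar crossover made of parity gates \cite{M81}.

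\begin{lemma}\label{lem:circuit}
Every linear map $\Lambda:\F_2^p\to\F_2^q$ is computed by an order-preserving circuit.
\end{lemma}

\begin{proof}
Consider the operations that add one coordinate to an adjacent one. Three of them exchange two adjacent coordinates, so by Gaussian elimination they generate all invertible linear maps. Write $(x,y)\mapsto(x,y+\Lambda x)$ as a product of such operations. Take a sequence of copies of $[p+q]$, one more than there are operations. Join each copy to the next by the arcs $i\to i$ and by one arc $i\to i\pm1$ for the corresponding operation. The inputs are the first $p$ vertices of the first copy, and the outputs are the last $q$ vertices of the last copy. This circuit computes $\Lambda$. At each step, at most one of two disjoint paths changes position, and only by one, so their order is kept.
\end{proof}

Let $K_0=1$, let $K_j=r^{7r+5j}$ for $j\in[r]$, and let $b=K_r=r^{12r}$. A {\em row} is an ordered set of $b$ vertices. Order the arcs of $H$ arbitrarily. The digraph $G$ has a row $R_a$ for each arc $a$ of $H$, and two rows $A_u$ and $B_u$ for each vertex $u$ of $H$. If $u$ has level $j$, split $A_u$ and $B_u$ into $K_j$ intervals of equal size, called {\em blocks} of level $j$. Choose a uniform random permutation $\rho_u$ of $[K_j]$, independently for each $u$. Then add the following for each $u$.
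\begin{enumerate}
\item An order-preserving circuit from the concatenation of the rows $R_a$ with $a$ entering $u$ to the row $A_u$, which computes the sum of these rows.
\item For all $i$ and $\beta$, an arc from the $i$th vertex of block $\beta$ of $A_u$ to the $i$th vertex of block $\rho_u(\beta)$ of $B_u$.
\item An order-preserving circuit from $B_u$ to the concatenation of the rows $R_a$ with $a$ leaving $u$, which undoes this permutation and copies the result to each of these rows.
\end{enumerate}
Apart from their inputs and outputs, the circuits use new vertices.

A fixed point of the parity network of $G$ is determined by its values on the rows $A_u$. The only constraint is that each $A_u$ carries the sum of the rows $A_{u'}$ over the in-neighbors $u'$ of $u$. So there are $2^{bd}$ fixed points. Every cycle of $G$ describes a closed walk of $H$, so $d$ of the rows $A_u$ form a feedback vertex set. By the feedback bound,
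\begin{equation}\label{eq:tight}
\tau(G)=bd\qquad\text{and}\qquad\phi(G)=2^{bd}.
\end{equation}

\subsection{Number of disjoint cycles}

The {\em level} of a cycle of $G$ is the largest level $j\geq1$ visited by the corresponding closed walk of $H$. The cycle is {\em light} if this walk visits $V_j$ at most $r$ times. A {\em $j$-bundle} is a packing of $r^{r-4}K_j$ light cycles of level $j$, no two of which meet the same block of level $j$.

\begin{lemma}\label{lem:bundle}
With positive probability, $G$ has no $j$-bundle for any $j\in[r]$.
\end{lemma}

\begin{proof}
Fix $j$ and let $t=r^{r-4}K_j$. Since $|V_j|=r^{r-1}$, the rows $A_u$ with $u\in V_j$ have $r^3t$ blocks in total. Given a $j$-bundle, {\em mark} for each of its cycles one of these blocks that the cycle meets. Then each cycle of the bundle meets exactly one marked block. Call a vertex {\em used} if it lies on a cycle of the bundle. The {\em record} of the marked bundle consists of:
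\begin{enumerate}
\item the number of used vertices in each row $R_a$, and in each block of each row $A_u$ with $u\in V_1\cup\dots\cup V_{j-1}$;
\item the number of used vertices in each block of $A_u$ and of $B_u$, for each $u\in V_j$;
\item the set of marked blocks.
\end{enumerate}
The first part has at most $(2r)^r+2t/r^2\leq t/r$ entries, so it takes at most $(b+1)^{t/r}\leq r^{13t}$ values. The cycles are light, so the second part takes at most $\binom{r^3t+rt}{rt}^2\leq r^{6rt}$ values. The third takes at most $\binom{r^3t}{t}\leq r^{4t}$ values. Hence there are at most $r^{(6r+17)t}$ possible records.

\medskip
Fix a record, and reveal the values of all the permutations except those on marked blocks. We claim that at most one choice of the remaining values gives a digraph with a marked bundle having this record.

Suppose that such a bundle exists. Describe a used vertex of a row by its {\em rank} among the used vertices of that row. We can follow a cycle of the bundle from row to row using only the record and the revealed values. Indeed, suppose that it passes through $B_u$ with a known rank. As the circuit is order-preserving, it has the same rank in the concatenation of the rows $R_a$ with $a$ leaving $u$. The first part of the record then gives the arc $a=uu'$ that it takes and its rank in $R_a$. In the same way we get its rank in $A_{u'}$. If $u'$ has level $0$, its rank in $B_{u'}$ is the same. If $u'$ has level between $1$ and $j-1$, that rank is determined by the block counts of $A_{u'}$ and by $\rho_{u'}$. If $u'$ has level $j$, the record tells us which block $\beta$ of $A_{u'}$ the cycle meets, and its rank inside this block. If $\beta$ is not marked, then $\rho_{u'}(\beta)$ and the block counts of $B_{u'}$ give its rank in $B_{u'}$. Higher levels do not occur.

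Now let $u\in V_j$, and consider a block of $B_u$ that is not the image of an unmarked block. It is the image of a marked block, so it contains a used vertex. Start from its first used vertex and follow the cycle until it reaches a marked block. This cycle meets only one marked block, so the block reached is the preimage of the block we started from. All remaining values are determined in this way, which proves the claim.

\medskip
Let $t_u$ be the number of marked blocks in $A_u$, so that $\sum_{u\in V_j}t_u=t$. By the claim, the inequality $i!\geq(i/e)^i$ and the convexity of $x\ln x$, the probability that the record occurs is at most
\[
\prod_{u\in V_j}\frac1{t_u!}\leq\Big(\frac{e|V_j|}{t}\Big)^t=\Big(\frac{er^3}{K_j}\Big)^t\leq r^{-(7r+1)t}.
\]
So a $j$-bundle exists with probability at most $r^{(16-r)t}<1/r$. A union bound over $j$ completes the proof.
\end{proof}

\begin{theorem}[Lower bound for general networks]\label{thm:general}
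For every $r\geq20$ there is a digraph $G$ with $\phi(G)=2^\tau$ and $0<r^2\nu/4\leq\tau\leq r^{13r}$. Consequently,
\[
h(k)\geq\log\phi(k)=\Omega\left(k\Big(\frac{\log k}{\log\log k}\Big)^2\right).
\]
\end{theorem}

\begin{proof}
Take $G$ as in Lemma~\ref{lem:bundle}, and consider any packing. By \eqref{eq:turns}, a cycle that is not light contains more than $r^2$ of the $br^r$ vertices of the rows $A_u$ with $u\in V_0$. So the packing has at most $br^{r-2}$ such cycles.

A light cycle of level $j$ meets at most $r$ blocks of the rows $A_u$ with $u\in V_j$, and each has size $b/K_j$. So it shares a block of level $j$ with at most $rb/K_j$ cycles of the packing, itself included. If the packing had $br^{r-3}$ light cycles of level $j$, we could therefore select a $j$-bundle greedily. Summing over $j$, it has at most $br^{r-2}$ light cycles. Thus $\nu\leq2br^{r-2}$. By \eqref{eq:tight} we have $\phi(G)=2^\tau$ and $br^r/2\leq\tau\leq br^r=r^{13r}$, which proves the first assertion.

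Given a large $k$, choose the largest $r$ with $r^{13r}\leq k$, so that $r=\Omega(\log k/\log\log k)$. The disjoint union of $\lfloor k/\nu\rfloor\geq k/(2\nu)$ copies of $G$ has at most $k$ disjoint cycles, and its parity network has at least $2^{kr^2/8}$ fixed points.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have not determined the order of $\log\phi_m(k)$ asked for in \cite{ARS17}. Up to constant factors, it lies between $k\log k$ and $k^{17}\log^{44}k$. Most of the exponent $17$ comes from the length of the ladder, about $k^3$, which is raised to the fourth power in Lemma~\ref{lem:spine}. The main remaining question is whether $h(k)\leq k(\log k)^{O(1)}$. By Theorem~\ref{thm:general}, the exponent of the logarithm would have to be at least two.

\medskip
The proof of Theorem~\ref{thm:upper} makes no use of monotonicity, and it is still possible that $\log\phi_m(k)$ has order $k\log k$. The antichain encoding of Section~\ref{sec:monotone} does not transfer Theorem~\ref{thm:general} to monotone networks. It replaces each vertex by several copies, and disjoint paths can then cross inside the circuits of Lemma~\ref{lem:circuit}.

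\medskip
Finally, one can ask for a bound in terms of the maximum number $\nu^+$ of disjoint non-negative cycles in the signed interaction graph \cite{ARS17}. Since $\nu^+\leq\nu$, both lower bounds apply to this parameter. Our upper bound does not, because we have no control over the signs of the cycles found in a ladder.

\end{document}
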